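\documentclass[12pt]{article}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amssymb,amsmath,tikz}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\by}{\boldsymbol y}
\newcommand{\rmi}{\mathrm i}

\begin{document}

\title{Razumov--Stroganov correspondence for critical Potts models on cones and wedges}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The connection probabilities of critical percolation on a half-infinite cylinder or strip are known to be given by polynomial solutions of the quantum Knizhnik--Zamolodchikov equations, closely related to alternating-sign matrices. We show that for every $Q=4\cos^2(\pi/p)$ between $1$ and $4$ these polynomials give exactly all local probabilities of the critical random-cluster model, provided that the cylinder is opened to a cone of angle $(p-3)\pi$ and the strip to a wedge of angle $(p-3)\pi/2$. In particular, every correlation function of the critical three-state Potts model on the square lattice with the spins of one quadrant fixed to one colour is given by explicit finite sums and belongs to $\mathbb Q(\sqrt3)$.
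\end{abstract}

\section{Introduction}

The random-cluster model is a random subgraph of a given graph in which each edge present has a prescribed weight and each connected component has weight $Q$. For $Q=1$ it is bond percolation, and for integer $Q\ge2$ it is equivalent to the $Q$-state Potts model. On a planar graph the components are bounded by curves, and the way in which these curves join the boundary points is called the link pattern. Following observations of Batchelor, de Gier and Nienhuis \cite{BGN}, Razumov and Stroganov conjectured \cite{RS1} that for critical percolation on a half-infinite cylinder the probabilities of the link patterns are proportional to numbers of alternating-sign matrices. This was proved by Cantini and Sportiello \cite{CS}. Other boundary conditions lead to symmetry classes of such matrices \cite{RS2}, which are enumerated by means of square ice \cite{Kup,RS3}. For a recent application to percolation see \cite{ABC}.

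With spectral parameters the unnormalized probabilities become polynomials \cite{DZ1}. Pasquier \cite{Pas} and Di Francesco and Zinn-Justin \cite{DZ2,DF,DZ4} deformed them to arbitrary $Q$ as solutions of the level one quantum Knizhnik--Zamolodchikov (qKZ) equations. The deformed polynomials keep their relation to enumeration \cite{DZ3,DZ4}, but they no longer form an eigenvector of the transfer matrix. In the present paper we show that they are still exact probabilities of the critical model, in a different geometry. The idea that correlation functions obey qKZ equations whose step is fixed by the total angle comes from corner transfer matrices \cite{JMN,JKKMW}, and in the plane it leads to multiple integrals \cite{JM}. We choose the angle for which the solution is a polynomial, and identify this polynomial with the infinite-volume measure rigorously. Other angles are not treated. Unlike results on scaling limits \cite{OA}, the formulas are exact at every lattice distance.

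In Section 2 we define the critical loop model on cones and wedges tiled by rhombi, and describe how these domains are exhausted by finite regions.

In Section 3 we introduce an auxiliary vertex model on a finite triangular graph and derive exchange relations for its partition function.

In Section 4 we identify this partition function with the qKZ polynomials. Their existence and recursive relations are known. We derive them again because we need a representation which shows that the polynomials are nonnegative for all the boundaries that occur.

In Section 5 we prove the main result, formula (\ref{main}). It says that the infinite part of the cone or wedge lying outside a finite region can be replaced by a sum over link patterns with the qKZ polynomials as weights.

In Section 6 we consider two special cases. For a straight boundary the probabilities are weighted numbers of alternating-sign matrices, for every $Q$. For $Q=3$ the wedge consists of three quadrants of the square lattice, and we obtain the correlation functions of the three-state Potts model.

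Throughout the paper $p>3$ is a real number, and
\begin{gather*}
[x]=\frac{\sin(\pi x/p)}{\sin(\pi/p)},\qquad \tau=[2]=\sqrt Q,\qquad \kappa=p-3,\\
[x]_0=1,\qquad [x]_1=[x],\qquad [x]_2=[x][x-1],\qquad x^*=p+1-x.
\end{gather*}
Since $[p-x]=[x]$, we have
\begin{equation}
[x]_m[x^*]_{2-m}=[x]_2,\qquad m=0,1,2. \label{star}
\end{equation}
From now on angles and directions are measured in units of $\pi$.

\section{Loop models on cones and wedges}

We treat two cases together. The value $d=1$ refers to a cone of total angle $\kappa$, and $d=2$ to a wedge of angle $\kappa/2$. Choose directions $\beta_1,\dots,\beta_g$, and put
\[
\beta_0=\beta_g-\kappa,\quad \beta_{g+1}=\beta_1+\kappa\quad(d=1),\qquad
\beta_0=-\beta_1,\quad \beta_{g+1}=\kappa-\beta_g\quad(d=2).
\]
We require that $0<\beta_{j+1}-\beta_j<1$ for $0\le j\le g$.

The inner boundary of the domain is described by a word $\bx=(x_1,\dots,x_{2n})$ of real numbers, where $n\ge0$. It is a broken line with unit steps whose $i$th step has direction $x_i+\frac12$. Thus $x_i$ is the direction of the normal pointing to the right, into the domain. We suppose that the word is divided into $g$ consecutive blocks, possibly empty, and that each letter of the $j$th block differs from $\beta_j$ by less than $\frac12$. Such a word is called a \emph{boundary word}.

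To each step of the $j$th block attach a half-infinite column of unit rhombi going in the direction $\beta_j$. These columns form the $j$th strip, which is just a ray if the block is empty. Between the strips $j$ and $j+1$ glue an infinite sector tiled by rhombi with sides in the directions $\beta_j$ and $\beta_{j+1}$. For $d=1$ the strip $g+1$ is identified with the first one, so that the broken line is closed. For $d=2$ we keep only halves of the sectors before the first strip and after the last one, cutting them along their bisectors. These bisectors have directions $0$ and $\kappa/2$ and are called the walls. They are lined with half-rhombi. The gluing is abstract, so the total angle may exceed a full turn. The empty word gives a complete cone or wedge.

A state of the loop model is obtained by drawing in each rhombus two arcs which join midpoints of sides and cut off two opposite corners. If these corners have angle $t$, the rhombus has weight $[1-t]$. A half-rhombus has weight $1$ and carries one arc joining the midpoints of its two unit sides. Each closed loop has weight $\tau$.

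To exhaust the domain we use the following operation, called \emph{peeling} the $j$th strip. Remove the first rhombus of each of its columns or, if the strip is a ray, cut along its first edge. The word acquires the letter $\beta_j-\frac12$ just before the $j$th block and the letter $\beta_j+\frac12$ just after it. We assign them to the blocks $j-1$ and $j+1$, so that one column of each adjacent sector becomes part of a neighbouring strip. On the cone the word is read cyclically, and a letter increases by $\kappa$ when it passes from the beginning to the end. There are two exceptions.
\begin{itemize}
\item If a new step is a side of a half-rhombus, we remove this half-rhombus as well. This replaces the new letter $x$ by $-x$ at the first wall and by $\kappa-x$ at the second. The resulting letter is assigned to the $j$th block.
\item If $d=g=1$, the two new steps are sides of the corner rhombus of the only sector. We remove this rhombus as well, which interchanges the two cyclically adjacent letters.
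\end{itemize}
In all cases what remains is a domain of the same kind, with the same $\beta_j$ and a new boundary word.

Fix a sequence of peelings in which every strip occurs infinitely often. Let $\Lambda_N$ be the set of tiles removed in the first $N$ peelings, and let $\bx^N$ be the resulting word, with $\bx^0=\bx$. The regions $\Lambda_N$ exhaust the domain.

A link pattern is a noncrossing pairing of an even number of points. Boundary conditions for $\Lambda_M$ consist of a link pattern $\rho$ joining the steps of $\bx$ from the inside and a link pattern $\eta$ joining the steps of $\bx^M$ from the outside. They close all curves into loops. We denote by $\mathbb P_M^{\rho,\eta}$ the probability measure on the states of $\Lambda_M$ which is proportional to their weights.

This is a random-cluster measure. Indeed, colour the vertices of the tiling black and white alternately, with the vertices of the walls black. Call the black diagonal of a rhombus an open edge if no arc crosses it. The patterns $\rho$ and $\eta$ wire together the black boundary vertices which they do not separate, and the walls are wired together. By Euler's formula the number of loops is, up to a constant, the number of open edges plus twice the number of clusters. Hence a cluster has weight $Q$, and an open edge has weight
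\begin{equation}
\tau\,[1-t]/[t], \label{iso}
\end{equation}
where $t$ is the angle at the white corners of its rhombus. These are the critical isoradial weights \cite{DLM}. Interchanging the colours, we get the model with free walls.

Let $V_n$ be the vector space spanned by the link patterns of the points $1,\dots,2n$. The operator $u_i\colon V_{n-1}\to V_n$ inserts the arc $(i,i+1)$. The operator $v_i\colon V_n\to V_{n-1}$ joins the points $i$ and $i+1$ and removes them, giving a factor $\tau$ if a loop is closed. Put $e_i=u_iv_i$ and
\[
R_i(t)=\frac{[1-t]+[t]\,e_i}{[1+t]}.
\]
The rotation $\sigma$ sends each point $j$ to $j+1$ modulo $2n$. The nested pattern $\lambda_0$ joins $j$ to $2n+1-j$.

We use two standard facts about the Temperley--Lieb algebra, valid for irrational $p$ (see, for example, \cite{RSA}).
\begin{itemize}
\item[(a)] The space $V_n$ is irreducible under $e_1,\dots,e_{2n-1}$.
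\item[(b)] A vector killed by all $e_i$ acting within some set of more than $n$ consecutive points is zero.
\end{itemize}
The second holds because the Jones--Wenzl projector of these points fixes such a vector, while it kills every link pattern, since every pattern has an arc inside the set.

\section{Auxiliary vertex model and exchange relations}

The construction of this section uses several known ideas: the calculus of webs \cite{CKM}, here with real labels, the factorization of an $R$-matrix into two simpler operators \cite{Der}, and triangular graphs of the kind used for Schubert polynomials \cite{FK}. Expansions of qKZ polynomials into products of linear factors were studied in \cite{KZ}, and a lattice formula for a related loop model was found in \cite{GZ}.

Consider planar graphs with edges directed upwards. Each edge has a fixed real label and carries a variable number $0$, $1$ or $2$ of units. An edge with exactly one unit is drawn as a strand. At a \emph{merging} vertex two edges with labels $a,b$, carrying $l,m$ units, become one edge with label $a+b$, carrying $l+m\le2$ units. Its weight is $1$. A \emph{splitting} vertex is the reverse, and has weight
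\[
[a]_l\,[b]_m/[a+b]_{l+m}.
\]
In both cases the two strands are joined if $l=m=1$. Closed loops have weight $\tau$. After summation over the internal edges a graph represents a linear combination of pairings of its external strands. Both merging and splitting are clearly associative. The identities below are identities of meromorphic functions of the labels, and operators are composed from right to left.

Take two neighbouring edges. Let $A_r$ split an edge with label $r$ off the left one and merge it into the right one. Let $B_s$ transfer in the same way an edge with label $s$ from right to left. Everything in this section follows from the equality
\begin{equation}
B_sA_r=A_rB_s\quad\text{on edges with labels }(a,b),\quad\text{if } s-r=b-a. \label{sq}
\end{equation}

To prove it, consider a square with vertices $1,2,3,4$ whose sides $12,23,34,41$ have labels $k_1,k_2,k_3,k_4$ with sum $p+1$. A side with label $k$ carrying $m$ units is given weight $[k]_m$. For $\delta\in\{0,1,2\}^4$ let $F(\delta)$ be the sum of the weighted strand diagrams in which the two sides at vertex $i$ carry $\delta_i$ units in total. Let $G(\delta)$ be the same sum with the labels of opposite sides interchanged and with the totals $2-\delta_i$. Denote by $S_i$ the sum of the two labels at vertex $i$ of the first square, so that $S_3=S_1^*$ and $S_4=S_2^*$. We claim that
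\begin{equation}
G(\delta)\prod_{i=1}^4[S_i]_{\delta_i}=[S_1]_2[S_2]_2\,F(\delta). \label{FG}
\end{equation}
Both sides vanish unless $\delta_1+\delta_3=\delta_2+\delta_4$. By (\ref{star}) the claim is invariant under the symmetries of the square and under the interchange of the two squares. Therefore only five cases remain.

For $\delta=2200$, $2101$ and $1111$ we have $F=G$, and the product in (\ref{FG}) equals $[S_1]_2[S_2]_2$. For the other two cases use the identity $[x][z]+[y][x+y+z]=[x+y][y+z]$, which gives
\begin{align*}
P&=[k_1-1][k_3]+[k_2][k_4]=[S_1-1][S_2-1],\\
P'&=[k_1][k_3-1]+[k_2][k_4]=[S_1][S_2].
\end{align*}
For $\delta=1100$ the only diagram has coefficient $[k_1]$ in $F$ and $[k_1]P$ in $G$, as required. For $\delta=0000$ we have $F=1$ and
\[
G=[k_1]_2[k_3]_2+[k_2]_2[k_4]_2+\tau[k_1][k_2][k_3][k_4].
\]
Since $\tau[x][y]-[x-1][y]-[x][y-1]=[x+y]$ and $[x][y]-[x-1][y-1]=[x+y-1]$, we find
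\[
PP'-G=[k_2][k_4]\bigl([k_2+k_4-1]-[k_1+k_3]\bigr)=0.
\]
This proves (\ref{FG}).

Now let the incoming edges in (\ref{sq}) carry $l,m$ units and the outgoing ones $l',m'$ units. Each side of (\ref{sq}) is a square in which one edge, with label $h=b+r=a+s$, goes from a merging vertex to a splitting vertex. If it carries $j$ units, it contributes $1/[h]_j=[h^*]_{2-j}/[h]_2$. Put
\[
(k_1,k_2,k_3,k_4)=(r,h^*,s,a-r),\qquad \delta=(l,2-m,2-m',l').
\]
Then $(S_1,\dots,S_4)=(a,b^*,a^*,b)$, and the two sides of (\ref{sq}) are
\[
\frac{[a]_{m'}}{[a]_l[h]_2}\,F(\delta)\qquad\text{and}\qquad\frac{[b]_{l'}}{[b]_m[h]_2}\,G(\delta).
\]
They are equal by (\ref{FG}) and (\ref{star}). Thus (\ref{sq}) is proved.

On edges with labels $(a,b)$ the operator $X=B_{b-a}$ interchanges the labels. We draw it as the crossing of a row with label $a$, coming from the left, and a column with label $b$, coming from below. All units coming from the left turn upwards. Of the $m$ units coming from below, $r$ go straight and $m-r$ turn right, with weight
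\begin{equation}
[b-a]_r\,[a]_{m-r}/[b]_m. \label{cross}
\end{equation}
Write $X_i$ for $X$ acting on the $i$th and $(i+1)$st edges. On three edges with labels $(a,b,c)$ we have the Yang--Baxter equation
\begin{equation}
X_1X_2X_1=X_2X_1X_2. \label{yb}
\end{equation}
Indeed, by associativity we may suppose that both sides begin by splitting an edge $c-a$ off the third edge and end by merging an edge $c-a$ into the first. In between they act on the pair $(b,c-a)$ as $B_{c-b}A_a$ and $A_aB_{c-b}$ respectively, and (\ref{sq}) applies.

We also need a reflection equation. Given two edges, let $D_c$ split an edge with label $c$ off the right side of the second one. The operators $A$ and $B$ continue to act on the first two edges. Put $t=\zeta-\xi$ and
\[
U(\xi,\zeta)=D_\zeta A_\xi D_\xi\colon\ (\xi+1,\zeta+1)\longrightarrow(1,1,\zeta,\xi).
\]
Then
\begin{equation}
X_3\,U(\zeta,\xi)\,X_1=B_tA_t\,U(\xi,\zeta). \label{re}
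\end{equation}
To see this, note that $X_1=B_t$ commutes with the operators $D_c$. Applying (\ref{sq}) to the labels $(\xi+1,1)$, we get $U(\zeta,\xi)X_1=B_tD_\xi A_\zeta D_\zeta$. It remains to show that
\[
X_3D_\xi A_\zeta D_\zeta=A_tD_\zeta A_\xi D_\xi.
\]
By associativity both sides may begin by splitting the two edges into four, with labels $(1-t,\zeta,1+t,\xi)$. After that they act on the middle pair as $A_\xi B_1$ and $B_1A_\xi$, which are equal by (\ref{sq}).

Since $[1]_2=0$, each of the first two edges leaving $U$ carries at most one unit. If we require the first two outgoing edges in (\ref{re}) to be strands, the two edges entering $B_tA_t$ must also be strands. Then $A_t$ either leaves them in place, with weight $[1-t]$, or joins them, with weight $[t]$. In both cases $B_t$ returns two strands with weight $1/[1+t]$. Hence $B_tA_t$ acts in (\ref{re}) as $R_1(t)$.

\begin{figure}[ht]
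\centering
\begin{tikzpicture}[scale=.85,font=\small]
\foreach \j in {1,2,3,4}{
  \draw (\j,1.4-\j)--(\j,\j)--(4.8,\j) node[right]{$\xi_\j$};
  \draw[very thick] (\j,\j)--(\j-.4,\j+.4) node[above left=-2pt]{$\j$};
  \fill (\j,\j) circle (2pt);}
\foreach \i in {1,2,3}{\draw (\i+.45,1-\i)--(4.8,1-\i) node[right]{$b_\i^*$};}
\node at (1,.1){$2$}; \node at (2,-.9){$2$};
\node at (3,-1.9){$0$}; \node at (4,-2.9){$0$};
\end{tikzpicture}
\caption{The graph of $W$ for $n=d=2$. The numbers below the columns are numbers of units. The row $-4$ meets nothing and is not drawn. For $d=1$ the three lowest rows are absent.}
\label{fig}
\end{figure}

We can now define the partition function, see Figure \ref{fig}. Put
\[
\xi_j=x_j+1\quad(d=1),\qquad \xi_j=x_j+p/2\quad(d=2),\qquad b_j=\xi_j+1.
\]
The graph has columns $1,\dots,2n$ with labels $b_j$. At its top the $i$th column splits into an edge with label $1$, required to be a strand and ending at the point $i$, and a row with label $\xi_i$. This vertex has weight $1/[b_i]$. The row $i$ crosses the columns $j>i$. For $d=2$ there are also rows $-2n,\dots,-1$, placed in this order below the row $1$. The row $-i$ has label $b_i^*$, starts empty, and crosses the columns $j>i$. The first $n$ columns start with two units, the others start empty, and all rows end empty. The value of this graph is a vector $W(\bx)\in V_n$. We normalize it as
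\begin{equation}
\Phi(\bx)=\prod_{j=1}^n[b_j]_2^{\,d(j-n)}\prod_{j=1}^{2n}[b_j]^{d(n-1)+1}\;W(\bx). \label{Phi}
\end{equation}

Let $s_i\bx$ be the word with $x_i$ and $x_{i+1}$ interchanged, and apply $R_i(x_{i+1}-x_i)$ to $W(\bx)$. The tops of the columns $i$ and $i+1$, with the crossing between them, form $U(\xi_i,\xi_{i+1})$. By (\ref{re}) we can interchange its labels at the cost of two extra crossings. Move the one between the rows $i,i+1$ to the right using (\ref{yb}). It disappears with weight $1$, since the rows end empty. Move the one between the columns down to the lower end of the column $i$. If $i<n$, this column is full there, so nothing is transferred and the weight is $[b_i]_r/[b_{i+1}]_r$, where $r$ is the number of units in the column $i+1$. If $i\ge n$, then $r=0$ and the weight is $1$. For $d=1$ and $i<n$ we have $r=2$.

For $d=2$ we must also interchange the labels of the rows $-i$ and $-i-1$. Insert a crossing at their right ends and move it to the left through the columns $j>i+1$. It disappears with weight $1$, since the lower row starts empty. Only the crossing of the row $-i$ with the column $i+1$ still has its old labels. For $i\ge n$ it is empty. For $i<n$ its weight, together with the factor found above, is by (\ref{star})
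\[
\frac{[b_{i+1}-b_i^*]_r[b_i^*]_{2-r}}{[b_{i+1}]_2}\cdot\frac{[b_i]_r}{[b_{i+1}]_r}
=\frac{[b_i-b_{i+1}^*]_r[b_{i+1}^*]_{2-r}}{[b_i]_2}\cdot\frac{[b_i]_2^2}{[b_{i+1}]_2^2}.
\]
The first factor on the right is the weight of the same crossing with the labels interchanged.

Thus in both cases we obtain $W(s_i\bx)$, multiplied by $([b_i]_2/[b_{i+1}]_2)^d$ if $i<n$. The normalization (\ref{Phi}) absorbs this factor, and we come to the exchange relations
\begin{equation}
\Phi(s_i\bx)=R_i(x_{i+1}-x_i)\,\Phi(\bx),\qquad i=1,\dots,2n-1. \label{ex}
\end{equation}

\section{Recursive relations and positivity}

All identities of this section are continuous in $p$, so in proving them we suppose that $p$ is irrational. By a polynomial of degree $k$ in $x$ we mean a linear combination of the functions $\exp(\rmi\pi jx/p)$ with $j=-k,-k+2,\dots,k$.

With $t=x_{i+1}-x_i$, relations (\ref{ex}) can be written as
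\begin{equation}
[t]\,e_i\Phi(\bx)=[1+t]\,\Phi(s_i\bx)-[1-t]\,\Phi(\bx). \label{ex2}
\end{equation}
Three consequences hold for any solution. First, $e_i\Phi$ is symmetric in $x_i$ and $x_{i+1}$. Second, if $\lambda$ has no arc $(i,i+1)$, then $\Phi_\lambda/[1+t]$ is symmetric in these variables. Third, the values of $\Phi$ span an invariant subspace, so by (a) a solution is determined by its nested component $\Phi_{\lambda_0}$.

Let us show that $\Phi$ is a polynomial of degree $d(n-1)$ in each variable. No unit turns right from the last column, so exactly one enters it. A unit moves by at most one column in each row. Starting from the column $j\le n$, it needs at least $2n-j$ rows to reach the last column, and then goes straight through at most
\[
(2n-1)+(d-1)(j-1)-(2n-j)=d(j-1)
\]
crossings. Each has a weight of the form $[b_{2n}-a]/[b_{2n}]$, and the top vertex has weight $1/[b_{2n}]$. No other weight depends on $x_{2n}$. This proves the assertion for $x_{2n}$. Any other variable $x_j$ can be moved to the last place by (\ref{ex}). The matrices $R_i$ used for this are rational in $\exp(2\rmi\pi x_j/p)$, bounded at zero and infinity, and have poles only at points depending on the other variables. By definition, however, $\Phi$ can have poles in $x_j$ only where $[b_j]_2=0$. Hence it has none, and the degree is the same.

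Next we prove that $\Phi=c\,\Psi$, where $c$ does not depend on $\bx$ and $\Psi$ is a solution of (\ref{ex}) with
\begin{equation}
\Psi_{\lambda_0}=\prod_{i<j\le n}[1+x_j-x_i][1+x_i+x_j]^{d-1}\prod_{n<i<j}[1+x_j-x_i][2+x_i+x_j]^{d-1}. \label{nest}
\end{equation}
Divide $\Phi_{\lambda_0}$ by all the factors $[1+x_j-x_i]$ in (\ref{nest}). The quotient is symmetric in each half of the variables. It is a polynomial, because the set of its poles is symmetric too and contains no divisor $[1+x_i-x_j]=0$ with $i<j$. For $d=1$ its degree is zero, as required.

Let $d=2$ and $n\ge2$. If $1+x_1+x_2=0$, then $b_2-b_1^*=0$, and no unit goes straight at the crossing of the row $-1$ with the second column. The points $1$ and $2$ are then joined, so $\Phi_{\lambda_0}=0$. By symmetry and the degree bound, $\Phi_{\lambda_0}$ is the first product in (\ref{nest}) times a function $H$ of $x_{n+1},\dots,x_{2n}$. We display only its first argument. The antisymmetrization of $\Phi$ in $x_1,\dots,x_{n+1}$ is killed by $e_1,\dots,e_n$, and therefore vanishes by (b). Recall that the antisymmetrization of $\prod_{i<j\le n}[1+x_j-x_i]$ is $[1][2]\cdots[n]\prod_{i<j\le n}[x_j-x_i]$, and note that
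\[
[x_j-x_i][1+x_i+x_j]=Y_j-Y_i,\qquad Y_j=[x_j+\tfrac12]^2.
\]
Taking the nested component, we obtain
\[
\det\bigl(1,Y_k,\dots,Y_k^{n-1},H(x_k)\bigr)_{k=1}^{n+1}=0.
\]
So $H(x)$ is a polynomial in $[x+\frac12]^2$, and $H(x)=H(-1-x)$. For $j>n+1$ it is divisible by $[1+x_j-x]$, hence also by $[2+x+x_j]$. Symmetry and the degree bound now give (\ref{nest}).

Consider the region
\begin{equation}
0\le x_1\le\dots\le x_{2n}\le\kappa/d. \label{alc}
\end{equation}
Here all the numbers $a$ and $b-a$ in (\ref{cross}) lie between $1$ and $p$, and $1<b<p$. Hence every state has nonnegative weight. Take the state in which one unit turns right from each of the columns $i,\dots,n+i-1$ in the row $i$, for $i=1,\dots,n$, and no other unit turns right. It has the nested pattern, and its weight is positive in the interior of (\ref{alc}). Therefore $c>0$ for all $p>3$. The vector $\Psi=\Phi/c$ is thus well defined and continuous in $p$. It is the polynomial solution of \cite{Pas,DZ2} for $d=1$ and of \cite{DF,DZ4} for $d=2$. In the region (\ref{alc}) its components are nonnegative and the nested one is positive. For the empty word we put $\Psi=1$.

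Let $\by=(y_1,\dots,y_{2n-2})$ and
\[
f_i=\prod_{j<i}[2+x-y_j]\prod_{j\ge i}[1+y_j-x]\prod_{j}[2+x+y_j]^{d-1}.
\]
We have the recursive relations
\begin{align}
\Psi(y_1,\dots,y_{i-1},x+1,x,y_i,\dots)&=f_i\,u_i\Psi(\by), \label{cup}\\
v_i\Psi(y_1,\dots,y_{i-1},x,x+1,y_i,\dots)&=\tau f_i\,\Psi(\by). \label{cap}
\end{align}
Indeed, on the left of (\ref{cup}) the components without the arc $(i,i+1)$ vanish, so this vector has the form $f_iu_i\Psi^{(i)}$. The directly verified identity
\[
R_i(t-1)R_{i+1}(t)\,u_i=\frac{[2-t]}{[1+t]}\,u_{i+1}
\]
with $t=y_i-x$ shows that $\Psi^{(i)}$ does not depend on $i$. Taking $i=1$, we see that it satisfies the exchange relations in $\by$. Taking $i=n$, we see that its nested component is given by (\ref{nest}). This proves (\ref{cup}), and (\ref{cap}) follows since $R_i(1)=e_i/\tau$.

The recursive relations imply the boundary equations
\begin{align}
\Psi(\bx)&=\sigma\Psi(x_2,\dots,x_{2n},x_1+\kappa)&&(d=1), \label{cyc}\\
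\Psi(\bx)&=\Psi(-x_1,x_2,\dots,x_{2n})=\Psi(x_1,\dots,x_{2n-1},\kappa-x_{2n})&&(d=2). \label{refl}
\end{align}
We use induction on $n$, the case $n=1$ being trivial. Each equation changes one variable. The difference $\Delta$ of its two sides satisfies the exchange relations in the other $2n-1$ variables. The factor $f_i$ is the same on both sides, because $\kappa=p-3$ gives $[1+(y+\kappa)-x]=[2+x-y]$. So by (\ref{cup}) and the induction hypothesis $\Delta$ vanishes when $x_j=x_i-1$ for two neighbours $i<j$ among these variables. By (\ref{ex}) the same holds for any $i<j$ among them. Hence $\Delta=\phi\prod_{i<j}[1+x_j-x_i]$, where the vector $\phi$ does not depend on these variables, by the degree bound. Now (\ref{ex2}) shows that $\phi$ is killed by all $e_i$ acting within the $2n-1$ points, and $\phi=0$ by (b).

Finally, let us show that \emph{for every boundary word the vector $\Psi(\bx)$ is nonzero and has nonnegative components.} Extend the word to a doubly infinite sequence by $x_{j+2n}=x_j+\kappa$ if $d=1$, and by $x_{1-j}=-x_j$, $x_{4n+1-j}=\kappa-x_j$ if $d=2$. The block condition implies that
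\begin{equation}
x_j>x_i-1\quad\text{for all } i<j. \label{adm}
\end{equation}
We prove the assertion for all words satisfying (\ref{adm}), by induction on the number of inversions per period. This number is finite because $\kappa>0$.

If there are no inversions and $d=2$, the word lies in (\ref{alc}). If $d=1$, it does so after a common shift of all letters, which changes neither (\ref{ex}) nor (\ref{nest}), and therefore does not change $\Psi$. If there are inversions, interchange two neighbours $x_i>x_{i+1}$, together with their periodic and reflected copies. This preserves (\ref{adm}) and lowers the number of inversions. At a wall it does not change $\Psi$, by (\ref{refl}). Otherwise, after a rotation if necessary, $\Psi(\bx)=R_i(t)\Psi(s_i\bx)$ with $0<t<1$. The matrix $R_i(t)$ has nonnegative entries and a positive diagonal, which completes the induction.

\section{The qKZ polynomials and probabilities}

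Return to the model of Section 2 and let $N\le M$. A state of $\Lambda_M$ restricts to a state $\omega$ of $\Lambda_N$. Its remaining arcs, together with $\eta$, join the steps of $\bx^N$ in a link pattern $\lambda$. Denote by $w(\omega)$ the product of the weights of the tiles of $\Lambda_N$, and by $\ell(\rho,\omega,\lambda)$ the number of loops formed by $\rho$, $\omega$ and $\lambda$. Our main result is the following.

\medskip
\noindent\emph{Let $1<Q<4$. For every cone or wedge of Section 2, every $\rho$ and every $N\ge0$,
\begin{equation}
\lim_{M\to\infty}\mathbb P_M^{\rho,\eta}(\omega,\lambda)=\frac1{Z}\,w(\omega)\,\tau^{\ell(\rho,\omega,\lambda)}\,\Psi_\lambda(\bx^N), \label{main}
\end{equation}
uniformly in the outer boundary condition $\eta$. Here $Z$ is the sum of the numerators over $\omega$ and $\lambda$.}
\medskip

We first show that the vectors $\Psi(\bx^N)$ are consistent. Let $T_N$ take a link pattern on $\bx^{N+1}$ to the weighted sum of the patterns on $\bx^N$ obtained by undoing the last peeling. Put the tiles back one at a time. A half-rhombus does not change the pattern and reflects an end letter, in agreement with (\ref{refl}). A rhombus interchanges two neighbouring letters $x<x'$ and acts as
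\[
[1-t]+[t]\,e_i=[1+t]\,R_i(t),\qquad t=x'-x,
\]
in agreement with (\ref{ex}). Cyclic renumbering on the cone agrees with (\ref{cyc}). When all tiles are back, the letter $\beta_j+\frac12$ has passed through the $j$th block and stands just after $\beta_j-\frac12$. These two steps are the two sides of one edge. Gluing them acts as $v_i$, and (\ref{cap}) applies. Consequently
\begin{equation}
T_N\Psi(\bx^{N+1})=c_N\Psi(\bx^N). \label{cons}
\end{equation}
The number $c_N$ is positive, since both vectors are nonzero and nonnegative, and $T_N$ is a nonnegative matrix without zero columns.

Choose $\eta$ at random, with probability proportional to $\Psi_\eta(\bx^M)$ times the partition function of $\Lambda_M$ with boundary conditions $\rho,\eta$. This is possible because $\Psi(\bx^M)$ is nonnegative. By (\ref{cons}) the average of $\mathbb P_M^{\rho,\eta}(\omega,\lambda)$ is exactly the right-hand side of (\ref{main}), for every $M\ge N$. It remains to prove that the dependence on $\eta$ disappears as $M\to\infty$.

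For this we use the FKG inequality and the monotonicity in boundary conditions, valid for $Q\ge1$ \cite{Gri}, and the crossing estimate of Duminil-Copin, Li and Manolescu \cite[Corollary 3.3]{DLM}. It concerns the weights (\ref{iso}), with $1\le Q\le4$, on a rhombic tiling of the plane which is combinatorially a square grid and has angles bounded away from $0$ and $1$. Periodicity is not required. It states that a large rectangle of given aspect ratio is crossed lengthwise by an open path with probability bounded below, uniformly in its size and in the boundary conditions imposed at a distance from it comparable to its width. By the FKG inequality the same holds for an open circuit in an annulus of given shape.

A strip together with the two adjacent complete sectors unfolds to a part of such a tiling. Fix a small $\varepsilon>0$. For large $L$ every disc of radius $\varepsilon L$ at distance of order $L$ from the inner boundary is therefore a disc in one of $g$ such tilings, possibly cut by a wall. In the latter case declare all edges on and beyond the wall open. By monotonicity this only increases the probability of an open circuit.

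Take a curve of length $O(L)$, at distance of order $L$ from the inner boundary, which goes around the cone or from one wall to the other. Place along it a bounded number of annuli, each well inside such a disc, so that circuits in consecutive annuli must intersect. By the FKG inequality they all contain open circuits with probability bounded below, whatever the state outside the discs. In that case there is an open \emph{barrier}, that is, an open circuit around the cone or an open path between the walls. Apply this to a geometric sequence of values of $L$ for which the sets of discs are disjoint. We conclude that the probability of an open barrier in $\Lambda_M\setminus\Lambda_N$ tends to $1$, uniformly in $\eta$.

Let $\eta_1$ be the pattern which wires all black vertices of the outer boundary. Couple $\mathbb P_M^{\rho,\eta}$ and $\mathbb P_M^{\rho,\eta_1}$ monotonically, revealing the edges from the outside until the outermost open barrier of the smaller state is found. This barrier is open in both states. The conditional measures inside it coincide, so the states can be taken equal there. No arc crosses an open edge. Hence, if the barrier lies outside $\Lambda_N$, the two states have the same $\omega$ and the same $\lambda$. This completes the proof of (\ref{main}).

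The limit measure does not depend on the sequence of peelings. Indeed, the measure on any larger region restricts to a mixture of the measures $\mathbb P_M^{\rho,\eta}$, and the convergence is uniform in $\eta$.

\section{Alternating-sign matrices and the three-state Potts model}

Let $d=1$ and $\bx=(0,\dots,0)$, with all letters in the first block and $\beta_1=0$. The domain is a half-infinite strip of squares, of width $2n$, whose two sides are joined through sectors of total angle $\kappa$. As $Q\to1$ this angle tends to zero, and the domain becomes the cylinder of \cite{RS1}.

In (\ref{cross}) we now have $a=b-a=1$. Regard the segment of the column $j$ just below the row $i$ as a vertex $(i,j)$. It sends at most one unit straight up and at most one to $(i+1,j+1)$. Its weight is $1$ if it is empty and $1/\tau$ otherwise. The vertices with $j\le n$ are all full, and they merely lead the strand from the point $i\le n$ along the row $i$. The vertices with $j-i\ge n$ are empty. The remaining ones form an $n\times n$ grid, whose lines are given by constant $j-i$ and by constant $j$. It carries square ice with domain wall boundary conditions, and so the states are in bijection with the alternating-sign matrices $A$ of order $n$.

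Explicitly, place the entries of $A$ at the vertices of the grid. An edge is occupied if the sum of the entries to its left in its row, or above it in its column, is zero. At a vertex with two occupied edges join them. At a vertex with four, join the left edge to the lower one and the upper edge to the right one. Number the ends on the left side from bottom to top, and then those on the upper side from left to right. We obtain a link pattern $\lambda(A)$ and some number $\ell(A)$ of closed loops. These curves are different from the fully packed loops used in \cite{RS1,CS}. Let $\nu(A)$ be the number of empty vertices, and let $\ell(\rho,\lambda)$ be the number of loops formed by $\rho$ and $\lambda$. Formula (\ref{main}) with $N=0$ shows that for every $1<Q<4$ the link pattern of the critical model on the cone has the distribution
\begin{equation}
\mathbb P^\rho(\lambda)\ \propto\ \tau^{\ell(\rho,\lambda)}\sum_{A:\ \lambda(A)=\lambda}\tau^{\nu(A)+\ell(A)}. \label{asm}
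\end{equation}
For $p=7/2$ and $g=1$ the cone is the quotient of the square lattice by a quarter-turn. Then (\ref{asm}) describes the exterior of the graph used for the quarter-turn symmetric matrices in \cite{Kup} and in \cite[Figure 1]{RS3}.

Now let $d=2$ and $p=6$, so that $Q=3$. Take the empty word and $(\beta_1,\beta_2,\beta_3)=(\frac14,\frac34,\frac54)$. All rhombi are squares, and the black vertices fill three quadrants of a square lattice. The model is the random-cluster representation of the isotropic critical three-state Potts model on $\mathbb Z^2$ in which the spins at the sites $(i,j)$ with $i,j\le0$ are fixed to one colour. After each strip has been peeled $k$ times, the word consists of $2k$ letters $\frac14$, then $2k$ letters $\frac34$, and then $2k$ letters $\frac54$. It lies in the region (\ref{alc}). Thus (\ref{main}) and (\ref{Phi}) express every probability as a ratio of two finite sums of nonnegative terms.

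The components of $\Psi$ are now Laurent polynomials in $z_j=\exp(\rmi\pi x_j/3)$ with coefficients in $\mathbb Q(e^{\rmi\pi/6})$. The simultaneous shift $x_j\to x_j+3$ preserves (\ref{ex}) and (\ref{nest}), and hence $\Psi$. So only monomials of even total degree occur. For our words all $z_j$ are odd powers of $e^{\rmi\pi/12}$. The values of the components are therefore real elements of $\mathbb Q(e^{\rmi\pi/6})$, that is, elements of $\mathbb Q(\sqrt3)$. The weight $w(\omega)$ is constant, and $\tau=\sqrt3$. Finally, the pair $(\omega,\lambda)$ determines which sites of $\Lambda_N$ are connected to each other and to the walls, and the spins are obtained by colouring the clusters not connected to the walls independently and uniformly. We conclude that \emph{the probability of any prescribed colours at finitely many sites belongs to $\mathbb Q(\sqrt3)$.} The same argument with $p=4$ gives $\mathbb Q(\sqrt2)$ for the Ising model in a quadrant.

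Some of the probabilities are simple products. Starting from the empty word, peel the middle ray $n$ times. This cuts $n$ edges of the tiling along the diagonal issuing from the corner, and gives the word with $n$ letters $\frac14$ followed by $n$ letters $\frac54$. The cut edges are crossed by $n$ different loops exactly when $\lambda=\lambda_0$. By (\ref{nest}) the numerator in (\ref{main}) is then $\tau^n([\frac32][\frac92])^{n(n-1)/2}$. Applying (\ref{cap}) $n$ times, we find $Z=\tau^n([2]^2[\frac52][\frac72])^{n(n-1)/2}$. Hence this event has probability
\[
\left(\frac{4-2\sqrt3}{3}\right)^{n(n-1)/2}.
\]
For $n=2$ it is the event that the site $(1,1)$ is not connected to the corner. Thus the magnetization of the critical three-state Potts model at this site is exactly $(2\sqrt3-1)/3$.

\begin{thebibliography}{99}

\bibitem{ABC} M.~Akyazi-Zavadski, N.~Berestycki and S.~Chhita, \emph{On Romik's rationality conjectures for critical percolation}, arXiv:2611.26570.

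\bibitem{BGN} M.~T.~Batchelor, J.~de Gier and B.~Nienhuis, \emph{The quantum symmetric XXZ chain at $\Delta=-1/2$, alternating-sign matrices and plane partitions}, J. Phys. A {\bf 34} (2001) L265.

\bibitem{CS} L.~Cantini and A.~Sportiello, \emph{Proof of the Razumov--Stroganov conjecture}, J. Combin. Theory A {\bf 118} (2011) 1549.

\bibitem{CKM} S.~Cautis, J.~Kamnitzer and S.~Morrison, \emph{Webs and quantum skew Howe duality}, Math. Ann. {\bf 360} (2014) 351.

\bibitem{Der} S.~E.~Derkachov, \emph{Factorization of the R-matrix. I}, arXiv:math/0503396.

\bibitem{DF} P.~Di Francesco, \emph{Boundary qKZ equation and generalized Razumov--Stroganov sum rules for open IRF models}, arXiv:math-ph/0509011.

\bibitem{DZ1} P.~Di Francesco and P.~Zinn-Justin, \emph{Around the Razumov--Stroganov conjecture: proof of a multi-parameter sum rule}, Electron. J. Combin. {\bf 12} (2005) R6.

\bibitem{DZ2} P.~Di Francesco and P.~Zinn-Justin, \emph{Quantum Knizhnik--Zamolodchikov equation, generalized Razumov--Stroganov sum rules and extended Joseph polynomials}, J. Phys. A {\bf 38} (2005) L815.

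\bibitem{DZ3} P.~Di Francesco and P.~Zinn-Justin, \emph{Quantum Knizhnik--Zamolodchikov equation, totally symmetric self-complementary plane partitions and alternating sign matrices}, arXiv:math-ph/0703015.

\bibitem{DZ4} P.~Di Francesco and P.~Zinn-Justin, \emph{Quantum Knizhnik--Zamolodchikov equation: reflecting boundary conditions and combinatorics}, arXiv:0709.3410.

\bibitem{DLM} H.~Duminil-Copin, J.-H.~Li and I.~Manolescu, \emph{Universality for the random-cluster model on isoradial graphs}, Electron. J. Probab. {\bf 23} (2018), arXiv:1711.02338.

\bibitem{FK} S.~Fomin and A.~N.~Kirillov, \emph{The Yang--Baxter equation, symmetric functions, and Schubert polynomials}, Discrete Math. {\bf 153} (1996) 123.

\bibitem{GZ} A.~Garbali and P.~Zinn-Justin, \emph{Shuffle algebras, lattice paths and the commuting scheme}, arXiv:2110.07155.

\bibitem{Gri} G.~Grimmett, \emph{The Random-Cluster Model}, Springer, 2006.

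\bibitem{JKKMW} M.~Jimbo, R.~Kedem, H.~Konno, T.~Miwa and R.~Weston, \emph{Difference equations in spin chains with a boundary}, Nucl. Phys. B {\bf 448} (1995) 429.

\bibitem{JM} M.~Jimbo and T.~Miwa, \emph{Quantum KZ equation with $|q|=1$ and correlation functions of the XXZ model in the gapless regime}, J. Phys. A {\bf 29} (1996) 2923.

\bibitem{JMN} M.~Jimbo, T.~Miwa and A.~Nakayashiki, \emph{Difference equations for the correlation functions of the eight-vertex model}, J. Phys. A {\bf 26} (1993) 2199.

\bibitem{KZ} A.~Knutson and P.~Zinn-Justin, \emph{Grassmann--Grassmann conormal varieties, integrability, and plane partitions}, Ann. Inst. Fourier {\bf 69} (2019) 1087.

\bibitem{Kup} G.~Kuperberg, \emph{Symmetry classes of alternating-sign matrices under one roof}, Ann. of Math. {\bf 156} (2002) 835.

\bibitem{OA} OpenAI, \emph{Conformal limits of critical square-lattice random-cluster interfaces}, preprint (2026), github.com/openai/math.

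\bibitem{Pas} V.~Pasquier, \emph{Quantum incompressibility and Razumov Stroganov type conjectures}, Ann. Henri Poincar\'e {\bf 7} (2006) 397.

\bibitem{RS1} A.~V.~Razumov and Yu.~G.~Stroganov, \emph{Combinatorial nature of the ground-state vector of the $O(1)$ loop model}, Theor. Math. Phys. {\bf 138} (2004) 333.

\bibitem{RS2} A.~V.~Razumov and Yu.~G.~Stroganov, \emph{$O(1)$ loop model with different boundary conditions and symmetry classes of alternating-sign matrices}, Theor. Math. Phys. {\bf 142} (2005) 237.

\bibitem{RS3} A.~V.~Razumov and Yu.~G.~Stroganov, \emph{Enumeration of quarter-turn symmetric alternating-sign matrices of odd order}, Theor. Math. Phys. {\bf 149} (2006) 1639.

\bibitem{RSA} D.~Ridout and Y.~Saint-Aubin, \emph{Standard modules, induction and the structure of the Temperley--Lieb algebra}, Adv. Theor. Math. Phys. {\bf 18} (2014) 957.

\end{thebibliography}

\end{document}
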